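\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sgn}{\mathrm{Sign}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cpf}{\CC\mathrm{PF}}

\title[Weight multiplicities of two-variable Weyl modules]{Weight Multiplicities of two-variable Weyl Modules:\\ an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a self-contained elementary proof of Loktev's Fuss--Narayana formula for the weight multiplicities of the two-variable Weyl modules $W^2(n\omega_1)$. The original proof rests on Haiman's $(n+1)^{n-1}$ theorem. We reprove that theorem using one identity for elementary symmetric functions, B\'ezout's theorem and Cayley's count of trees.
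\end{abstract}

\maketitle

\section*{Introduction}

Weyl modules are the universal finite-dimensional highest weight modules over current algebras \cite{CP}, \cite{FL1}. Loktev \cite{L} conjectured that their weight multiplicities are polynomial in the highest weight. His main explicit result \cite[Theorem~5]{L} concerns the module $W^2(n\omega_1)$ over $\gl_r\otimes\CC[x,y]$. It says that the weight $(k_1,\dots,k_r)$, where $k_1+\dots+k_r=n$, has multiplicity
$$\frac1{n+1}\binom{n+1}{k_1}\cdots\binom{n+1}{k_r}.$$
For $r=2$ these are the Narayana numbers. For $r=n$ and $k_1=\dots=k_n=1$ the weight space is the ring $DH_n$ of diagonal coinvariants, and the formula reads $\dim DH_n=(n+1)^{n-1}$. This equality is where the difficulty lies. We recall three approaches to it.

The first uses the Hilbert scheme of points in the plane. Haiman \cite{H2} deduced the equality from vanishing theorems, which depend on his polygraph and $n!$ theorems \cite{H1}. This is the result quoted in \cite{L}. Griffeth \cite{Gr} has recently found a short proof of the $n!$ theorem, but that paper does not determine $\dim DH_n$.

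The second is deformation. Gordon \cite{Go} used Cherednik algebras, and Feigin and Loktev \cite{FL2} used differential operators on a line. The latter argument is very short, but both give only the lower bound.

The third is due to Carlsson and Oblomkov \cite{CO}, and it is the closest to ours. They filter $DH_n$ by monomials in one of the two sets of variables and relate the subquotients to regular nilpotent Hessenberg varieties. Their proof uses affine Springer fibers and takes results of \cite{H2} as input.

We obtain the upper bound by writing down enough relations in such a filtration. The new step is Lemma~\ref{straight}, which derives Hessenberg-type relations directly from the power sums. It bounds each subquotient by a complete intersection, and the dimensions of these add up to the number of labelled trees. The table shows what replaces each ingredient of the original proof.

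\medskip
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Step & Source used in \cite{L} & Here\\
\hline\hline
Passing from $W^2(n\omega_1)$ to $DH_n$ & \cite{FL1} & Theorem~\ref{dual}\\
\hline
$\dim DH_n\le (n+1)^{n-1}$ & \cite{H2} & Theorem~\ref{upper}\\
\hline
The symmetric group action on $DH_n$ & \cite{H2} & Theorem~\ref{park}\\
\hline
\end{tabular}
\end{center}
\medskip

Section~1 defines the modules and reduces the problem to $DH_n$. Section~2 determines $DH_n$ and proves the formula (Theorem~\ref{main}). It ends with a separate short proof of the polynomiality result \cite[Corollary~4]{L}. None of the results in the works cited above is assumed.

\section{Two-variable Weyl modules}

\subsection{Notation}

Put $A=\CC[x,y]$, let $\epsilon\colon A\to\CC$ be evaluation at the origin, and let $A_\epsilon$ be its kernel. Let $V=\CC^r$ have basis $e_1,\dots,e_r$, and let $E_{ij}\in\gl_r$ be the matrix units. Weights are written in the standard basis $\ve_1,\dots,\ve_r$, so that $\omega_1=\ve_1$ and $\alpha_i=\ve_i-\ve_{i+1}$. The weight space of weight $\mu$ in a module $M$ is $M^\mu$. We write $[n]=\{1,\dots,n\}$, and $\sgn$ is the sign representation of the symmetric group $\Sigma_n$.

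For a vector space $\Omega$, let $S^n(\Omega)\subset\Omega^{\otimes n}$ be the symmetric tensors. Thus $S^n(A)$ is the ring of invariants in $A^{\otimes n}=\CC[x_1,\dots,x_n,y_1,\dots,y_n]$. Let $S^n(A)_\epsilon$ consist of the invariants without constant term.

\begin{defn}
The ring of \emph{diagonal coinvariants} is
$$DH_n=A^{\otimes n}\big/S^n(A)_\epsilon\cdot A^{\otimes n}.$$
\end{defn}

It is finite-dimensional, because $A^{\otimes n}$ is a finite module over its invariants.

\subsection{Highest weight modules}

\begin{defn}
The \emph{Weyl module} $W^2(n\omega_1)$ is the universal finite-dimensional $\gl_r\otimes A$-module generated by a vector $v$ such that
\begin{equation}\label{hw}
(E_{11}\otimes P)v=n\epsilon(P)v,\qquad (E_{ij}\otimes P)v=0\quad\text{for } i\le j,\ j>1,
\end{equation}
for all $P\in A$.
\end{defn}

For $r=1$ or $n=0$ it is one-dimensional, so in this section we take $r\ge2$ and $n\ge 1$. In a finite-dimensional module generated by such a vector, every weight has nonnegative last coordinate. The set of weights is stable under permutations, so all coordinates are nonnegative. Hence also
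\begin{equation}\label{int}
(E_{ij}\otimes P)v=0\quad (i>j>1),\qquad
\prod_{s=1}^{n+1}(E_{j_s1}\otimes P_s)\,v=0\quad (j_s>1).
\end{equation}
Let $W$ be the module defined by the relations \eqref{hw} and \eqref{int}. Once we know that $W$ is finite-dimensional, it is the Weyl module. It is graded by degree in $x,y$. By the Poincar\'e--Birkhoff--Witt theorem it is spanned by products of at most $n$ of the commuting elements $E_{j1}\otimes P$, $j>1$, applied to $v$.

\subsection{Schur--Weyl duality}

The algebra $\gl_r\otimes A$ acts on $S^n(V\otimes A)$, and this action commutes with multiplication by $S^n(A)$. So it acts on
$$T=S^n(V\otimes A)\big/S^n(A)_\epsilon\cdot S^n(V\otimes A)=(V^{\otimes n}\otimes DH_n)^{\Sigma_n},$$
where the second equality follows by averaging over $\Sigma_n$. The next theorem is due to Feigin and Loktev \cite{FL1}; we include a direct proof.

\begin{thm}\label{dual}
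We have $W^2(n\omega_1)\cong (V^{\otimes n}\otimes DH_n)^{\Sigma_n}$.
\end{thm}

\begin{proof}
Take $m$ so large that $DH_n$ vanishes in degrees $\ge m$, and put $B=A/A_\epsilon^m$. We may replace $A$ by $B$ in the definition of $T$. The quotient $M=W/W_{\ge m}$ is a finite-dimensional $\gl_r\otimes B$-module. The vector $e_1^{\otimes n}\in T$ satisfies \eqref{hw} and \eqref{int}, so there is a homomorphism $\theta\colon M\to T$ with $\theta(v)=e_1^{\otimes n}$. It suffices to invert $\theta$ for all such $m$, since then $W\cong T$.

For $u=(u_1,\dots,u_r)\in B^r=V\otimes B$ put $F(u)=\sum_{j>1}E_{j1}\otimes u_j$. On the affine hyperplane $\epsilon(u_1)=1$ define
$$\varphi(u)=e^{F(u/u_1)}v\in M.$$
This map is polynomial because $u_1-1$ is nilpotent, and its values span $M$. In $T$ we have $\theta(\varphi(u))=(u/u_1)^{\otimes n}=u^{\otimes n}$.

We claim that $\varphi$ has degree at most $n$. Let $c\in B$ with $\epsilon(c)=0$, and put $E=E_{12}\otimes c$, $w=u/u_1$ and $F=F(w)$. Then
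$$[E,F]=E_{11}\otimes cw_2-\sum_{j>1}E_{j2}\otimes cw_j,\qquad [[E,F],F]=-2F(cw_2w).$$
The next commutator with $F$ is zero, and both $E$ and $[E,F]$ kill $v$. Therefore
$$E\varphi(u)=-F(cw_2w)\varphi(u)=\frac{d}{ds}\Big|_{s=0}\varphi(u_1+scu_2,u_2,\dots,u_r).$$
Integrating gives $e^E\varphi(u)=\varphi(u_1+cu_2,u_2,\dots,u_r)$. Now let $\epsilon(a)=0$, let $u_2$ be invertible, and take $c=a/u_2$. We get
$$\varphi(1+ta,tu_2,\dots,tu_r)=e^E\varphi(1,tu_2,\dots,tu_r)=e^Ee^{tF(u)}v,$$
which has degree at most $n$ in $t$ by \eqref{int}. The directions $(a,u_2,\dots,u_r)$ with $u_2$ invertible are dense, so the claim follows.

By homogenizing, we can therefore write $\varphi(u)=\psi(u^{\otimes n})$ for a linear map $\psi\colon S^n(V\otimes B)\to M$. If $\epsilon(b)=1$, then $\varphi(bu)=\varphi(u)$, that is, $\psi(b^{\otimes n}u^{\otimes n})=\psi(u^{\otimes n})$. The tensors $b^{\otimes n}$ span $S^n(B)$ and the tensors $u^{\otimes n}$ span $S^n(V\otimes B)$. Hence $\psi$ vanishes on $S^n(B)_\epsilon\cdot S^n(V\otimes B)$ and descends to $T$. The maps $\theta$ and $\psi$ exchange the spanning families $\varphi(u)$ and $u^{\otimes n}$, so they are mutually inverse.
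\end{proof}

\section{Explicit results}

\subsection{Relations and trees}

We regard $DH_n$ as a module over $\CC[\mathbf x]=\CC[x_1,\dots,x_n]$, generated by the monomials $y^a$ with $a\in\ZZ_{\ge0}^n$. We add a dummy index $0$ and put $x_0=0$.

\begin{defn}
For $a\in\ZZ_{\ge0}^n$ define the \emph{heights} $h_0=0$ and $h_i=i+(n+1)a_i$ for $i\in[n]$. The \emph{energy} of $y^a$ is $\sum_i h_i^2$. For $i\in[n]$ put
$$U_i=\{k: h_k\ge h_i\},\qquad D_i=\{l: 0<h_i-h_l<n+1\},$$
where $k$ and $l$ range over $\{0,\dots,n\}$, and put
$$P_i(z)=\prod_{l\in D_i}(z-x_l),\qquad R_i=\sum_{k\in U_i}P_i(x_k)\in\CC[\mathbf x].$$
\end{defn}

All of these depend on $a$. The heights are distinct modulo $n+1$, and $R_i$ is homogeneous of degree $|D_i|$.

The $R_i$ are variants of the polynomials that present the cohomology of regular nilpotent Hessenberg varieties and form regular sequences there \cite{AHHM}, \cite{AHMMS}. The energy plays the role of the descent order in \cite{CO}. The following lemma refines the straightening of monomials by elementary symmetric functions, which goes back to Garsia and Stanton \cite{GS}.

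\begin{lem}\label{straight}
In $DH_n$, the element $R_iy^a$ is a $\CC[\mathbf x]$-linear combination of monomials $y^b$ of energy smaller than that of $y^a$.
\end{lem}

\begin{proof}
Write $U,D,P$ for $U_i,D_i,P_i$, and put $J=[n]\setminus D$. The polynomial $P$ has coefficients in $\CC[\mathbf x]$, and $P(x_l)=0$ for $l\in D$. Since the power sums $\sum_k x_k^jy_k^s$ with $j+s>0$ vanish in $DH_n$, we have
\begin{equation}\label{power}
\sum_{k\in J}P(x_k)y_k^s=\sum_{k=1}^nP(x_k)y_k^s=0\qquad\text{for } s\ge1,
\end{equation}
and also for $s=0$ if $P(0)=0$.

If $a_i=0$, then $0\in D$ and $J=U$. So $P(0)=0$, and \eqref{power} with $s=0$ says that $R_i=0$ in $DH_n$.

Let $a_i>0$, so that $a_k>0$ for all $k\in U$. Put $d=|U|$ and $y_I=\prod_{k\in I}y_k$. Let $\sigma_j$ be the $j$-th elementary symmetric function of the $y_k$ with $k\in J$. For $k\in J$, the sum of the $y_I$ over the $d$-element subsets $I\subset J$ containing $k$ equals $\sum_{s=1}^d(-1)^{s-1}\sigma_{d-s}y_k^s$. Hence, by \eqref{power},
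$$\sum_{I\subset J,\ |I|=d}\Big(\sum_{k\in I}P(x_k)\Big)y_I
=\sum_{s=1}^d(-1)^{s-1}\sigma_{d-s}\sum_{k\in J}P(x_k)y_k^s=0.$$
Multiply this by the monomial $y^a/y_U$. The term $I=U$ becomes $R_iy^a$. In any other term, the heights indexed by $U\setminus I$ go down by $n+1$, and equally many heights, indexed by $I\setminus U$, go up by $n+1$. Pair off these two sets. For $k\in U$ and $l\in J\setminus U$ we have $h_k-h_l>n+1$, because $l\notin D$. So each pair changes the energy by
$$-2(n+1)\big(h_k-h_l-(n+1)\big)<0.\qedhere$$
\end{proof}

\begin{lem}\label{ci}
We have $\dim\CC[\mathbf x]/(R_1,\dots,R_n)=\prod_{i=1}^n|D_i|$.
\end{lem}

\begin{proof}
If some $D_i$ is empty, then $R_i=|U_i|$ is a nonzero constant and both sides vanish. Assume that no $D_i$ is empty. By B\'ezout's theorem, $n$ forms of positive degree in $n$ variables whose only common zero is the origin generate an ideal whose codimension, as a vector space, is the product of their degrees. So let $(x_1,\dots,x_n)\in\CC^n$ be a common zero of the $R_i$; we must show that it is the origin.

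We prove, going down in height, that every $x_k$ with $k\in U_i$ is a root of $P_i$. For the highest $i$ this is the equation $R_i=0$. Otherwise let $j$ be the index immediately above $i$. Then $U_i=U_j\cup\{i\}$ and $D_j\subset D_i\cup\{i\}$. By induction, each $x_k$ with $k\in U_i$ is equal to $x_i$ or is a root of $P_i$. So $R_i$ equals $P_i(x_i)$ times the positive integer $|\{k\in U_i:x_k=x_i\}|$. Thus $x_i$ is a root too, which completes the induction.

For the lowest $i\in[n]$ we have $U_i=[n]$ and $D_i=\{0\}$, so $P_i(z)=z$. Hence all $x_k$ are zero.
\end{proof}

\begin{thm}\label{upper}
We have $\dim DH_n\le(n+1)^{n-1}$.
\end{thm}

\begin{proof}
List the monomials $y^a$ in order of weakly increasing energy, and filter $DH_n$ by the $\CC[\mathbf x]$-submodules generated by the initial segments of the list. The subquotient generated by $y^a$ is killed by $R_1,\dots,R_n$, by Lemma~\ref{straight}. So Lemma~\ref{ci} gives
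$$\dim DH_n\le\sum_a\prod_{i=1}^n|D_i|.$$
The right side counts the vectors $a$ together with a choice of a parent $p(i)\in D_i$ for each $i\in[n]$. Parents are lower than their children, so $p$ defines a tree on $\{0,\dots,n\}$ rooted at $0$.

Every such tree arises from exactly one $a$. Indeed, the heights are determined starting from $h_0=0$, since $h_i$ must be the unique integer congruent to $i$ modulo $n+1$ that lies strictly between $h_{p(i)}$ and $h_{p(i)}+n+1$. By Cayley's formula there are $(n+1)^{n-1}$ trees on $n+1$ labelled vertices.
\end{proof}

\begin{ex}
Let $n=3$ and $a=(1,1,0)$. The heights $h_1,h_2,h_3$ are $5,6,3$, and
$$R_1=x_1+x_2-2x_3,\qquad R_2=(x_2-x_1)(x_2-x_3),\qquad R_3=x_1+x_2+x_3.$$
So $y_1y_2$ contributes at most $2$. The monomials that contribute are $1$, $y_1$, $y_2$, $y_1y_2$, $y_1y_3$, $y_1^2y_2$, and the bound is $6+4+2+2+1+1=16$.
\end{ex}

\subsection{Parking representations}

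\begin{defn}
A \emph{parking function} is a map $f\colon[n]\to[n+1]$ such that $|f^{-1}([s])|\ge s$ for all $s\in[n]$. Let $\cpf_n$ be the permutation representation of $\Sigma_n$ on the parking functions.
\end{defn}

The next lemma is Pollak's classical cyclic argument, which is also used in \cite{L}.

\begin{lem}\label{cyc}
We have $\cpf_n^{\oplus(n+1)}\cong(\CC^{n+1})^{\otimes n}$ as representations of $\Sigma_n$. In particular, $\dim\cpf_n=(n+1)^{n-1}$.
\end{lem}

\begin{proof}
For any $f\colon[n]\to[n+1]$ put $g(s)=|f^{-1}([s])|-s$ for $0\le s\le n$, and extend $g$ by $g(s+n+1)=g(s)-1$. For $0\le c\le n$, the function $f-c$, reduced modulo $n+1$, is a parking function exactly when $g(s)\ge g(c)$ for $c<s\le c+n$. This holds exactly when $c$ is the first point at which $g$ attains its minimum on $\{0,\dots,n\}$. So exactly one of the $n+1$ shifts of $f$ is a parking function. Shifts commute with $\Sigma_n$, and the lemma follows.
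\end{proof}

The following theorem is Haiman's \cite{H2}. The surjection in its proof is the construction of Feigin and Loktev \cite{FL2}, written directly for $DH_n$.

\begin{thm}\label{park}
We have $DH_n\cong\cpf_n\otimes\sgn$ as representations of $\Sigma_n$.
\end{thm}

\begin{proof}
Identify a parking function $f$ with the monomial $\prod_i t_i^{f(i)-1}$. These monomials are exactly the divisors of the monomials occurring in $\Delta=\prod_{i<j}(t_j-t_i)$. The operators $X_i=\partial/\partial t_i$ and $Y_i=t_i\,\partial/\partial t_i$ act on their span $\cpf_n$. They generate it from $\Delta$: polynomials in the $Y_i$ isolate the monomials of $\Delta$, and the $X_i$ then produce all divisors.

Filter $\cpf_n$ by the length of the words in these operators that are applied to $\Delta$. The only nonzero commutators are $[X_i,Y_i]=X_i$. So $\gr\cpf_n$ is a module over $A^{\otimes n}$, generated by the class of $\Delta$.

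Let $Q\in S^n(A)$ be homogeneous of positive degree. The operator $Q(X,Y)$, written with the $X_i$ on the left, commutes with $\Sigma_n$ and does not raise the degree in $t$. So $Q(X,Y)\Delta$ is antisymmetric of degree at most $\deg\Delta$, and is therefore a scalar multiple of $\Delta$. Thus $Q$ kills the class of $\Delta$. We obtain an equivariant surjection
$$DH_n\otimes\sgn\longrightarrow\gr\cpf_n\cong\cpf_n.$$
It is an isomorphism by Theorem~\ref{upper} and Lemma~\ref{cyc}.
\end{proof}

\begin{rem}
Since the bound of Theorem~\ref{upper} is attained, each subquotient in its proof is the whole complete intersection of Lemma~\ref{ci}. So the bigraded Hilbert series of $DH_n$ is
$$\sum_a t^{a_1+\dots+a_n}\prod_{i=1}^n\frac{1-q^{|D_i|}}{1-q}.$$
Up to reversing the labels, the $|D_i|$ are the schedule numbers of Haglund and Loehr \cite{HL}. This is the formula they conjectured, previously proved in \cite{CM} and \cite{CO} with the help of \cite{H2}. Our count by trees is a version of its value at $q=t=1$.
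\end{rem}

\subsection{The formula for weight spaces}

\begin{thm}\label{main}
For all $r\ge1$ and $n\ge0$ we have $\dim W^2(n\omega_1)=\frac1{n+1}\binom{r(n+1)}{n}$. Moreover,
$$\dim W^2(n\omega_1)^{k_1\ve_1+\dots+k_r\ve_r}=\frac1{n+1}\binom{n+1}{k_1}\cdots\binom{n+1}{k_r}$$
if the $k_i$ are nonnegative integers with sum $n$, and all other weight spaces are zero.
\end{thm}

\begin{proof}
The cases $r=1$ and $n=0$ are trivial. Otherwise Theorem~\ref{dual}, Theorem~\ref{park} and Lemma~\ref{cyc} give isomorphisms of $\gl_r$-modules
$$W^2(n\omega_1)^{\oplus(n+1)}\cong\big(V^{\otimes n}\otimes(\CC^{n+1})^{\otimes n}\otimes\sgn\big)^{\Sigma_n}\cong{\textstyle\bigwedge^n}(V\otimes\CC^{n+1}).$$
The right side has a basis indexed by the $n$-element subsets of $[r]\times[n+1]$. The weight of a basis vector is the list of the sizes of the $r$ rows of its subset.
\end{proof}

\subsection{Polynomiality for generalized parking functions}

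This subsection is independent of the preceding ones. Let $\xi=(\xi_1\ge\dots\ge\xi_r\ge0)$ be a partition of $n$, with diagram $H_\xi=\{(i,s):1\le s\le\xi_i\}$. Consider the $n$-element subsets $H\subset[r]\times\ZZ_{>0}$ that have, for every $s$, at least as many cells as $H_\xi$ in the first $s$ columns. Let $K_\xi\subset\bigwedge^n(V\otimes\CC[t])$ be the span of the corresponding vectors $\bigwedge_{(i,s)\in H}e_i\otimes t^{s-1}$.

This $\gl_r$-module is the Schur--Weyl dual of the sign-twisted representation on generalized parking functions, denoted $\nabla_n^r(\cpf(\xi^t)\otimes\sgn)$ in \cite{L}. It is conjectured in \cite{FL2} to have the character of $W^2(\xi)$; we make no claim about that conjecture for general $\xi$. The following statement is \cite[Corollary~4]{L}, where it is derived from two quadratic recurrences.

\begin{prop}
Fix $\mu=\sum_k\mu^k\alpha_k$ with $\mu^k\in\ZZ_{\ge0}$. Then $\dim K_\xi^{\xi-\mu}$ is a polynomial in the differences $\lambda_k=\xi_k-\xi_{k+1}\ge0$, of degree $2\mu^k$ in $\lambda_k$.
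\end{prop}

\begin{proof}
For $1\le k<r$, call the columns $s$ with $\xi_{k+1}<s\le\xi_k$ the $k$-th \emph{zone}. In this zone every column of $H_\xi$ equals $[k]$.

Let $H$ have weight $\xi-\mu$. List the cells of $H_\xi\setminus H$ and those of $H\setminus H_\xi$ from left to right, and match them in order. The condition on $H$ says that each removed cell $(i,s)$ is matched with an added cell $(j,s')$ with $s'\le s$. Then $\xi_j<s'\le s\le\xi_i$. So $i<j$, the pair contributes $\alpha_i+\dots+\alpha_{j-1}$ to $\mu$, and both cells lie in the zones $i,\dots,j-1$. Hence $H$ differs from $H_\xi$ only inside the zones, and in at most $2\mu^k$ columns of the $k$-th zone.

Define the \emph{pattern} of $H$ by recording, for each zone, the ordered list of the columns of $H$ that differ from those of $H_\xi$. Both $\mu$ and the condition on $H$ depend only on the pattern, and not on $\xi$. Finitely many patterns are allowed. One with $c_k$ columns in the $k$-th list comes from $\prod_k\binom{\lambda_k}{c_k}$ subsets. So the dimension is a finite sum of such products, with $c_k\le2\mu^k$. All these bounds are attained by the pattern whose $k$-th list consists of $\mu^k$ columns $[k+1]$ followed by $\mu^k$ columns $[k-1]$. The products have positive leading coefficients, so no cancellation lowers the degree.
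\end{proof}

\end{document}
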